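# Border complexity and the counting hierarchy

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lower bounds on Boolean circuits are known to imply lower bounds on arithmetic circuits. We prove that they also imply lower bounds on border complexity. If the $m\times m$ permanent is a limit of polynomials with complex circuits of size $S(m)\ge m$, then every language in the third level of the counting hierarchy has circuits of size $S(n^{O(1)})^{O(1)}$ with oracle gates for the second level. In particular, the extended Mulmuley–Sohoni conjecture $\mathrm{VNP}\not\subseteq\overline{\mathrm{VQP}}$ holds unless the quasipolynomial counting hierarchy collapses. No form of the Riemann hypothesis is needed. We also show unconditionally that every family in $\overline{\mathrm{VNP}}$ is a projection of a family whose coefficients are computable in $\mathrm{CH}/\mathrm{poly}$.

## 1 Introduction

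One reason to expect that the permanent has no small arithmetic circuits is that such circuits would have implausible Boolean consequences. Bürgisser [9] made this precise over $\mathbb C$. Assuming the generalized Riemann hypothesis, the constants of a circuit can be moved into a small finite field, where a Boolean circuit can simulate the computation. Thus Boolean lower bounds for $\#\mathrm P$ give arithmetic lower bounds for the permanent.

Geometric complexity theory aims at a stronger statement: the permanent is not even a *limit* of polynomials with small circuits. This was conjectured by Mulmuley and Sohoni [24] for determinantal representations, and by Bürgisser [10] for general circuits; see [13]. Here the simulation breaks down, as the constants become Laurent series whose relevant parts may be exponentially long. It is open whether limits can be eliminated at polynomial or quasipolynomial cost, and even whether $\overline{\mathrm{VP}}\subseteq\mathrm{VNP}$ [16, 20]. The inclusion in $\mathrm{VNP}$ is known for restricted kinds of limits [8, 20]. This leaves the question whether lower bounds on border complexity follow from a separation of ordinary Boolean classes at all. We know of no earlier result of this kind.

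We answer the question affirmatively (Theorem 6.1): a border circuit for the permanent allows us to remove one level of the counting hierarchy, at a cost polynomial in the size of the circuit. Our Boolean hypothesis is stronger than Bürgisser's, but it involves no number theory.

The quantitative form of the theorem matters. Two recent preprints [15, 25] announce that $\mathrm{VP}\ne\mathrm{VNP}$. As reported in [17], the bound in [15] is $2^{\Omega((\log m)^{4/3})}$. We have not examined whether these arguments extend to border complexity. If they do, the polynomial case of our theorem is superseded. A bound of this order leaves open the extended conjecture $\mathrm{VNP}\not\subseteq\overline{\mathrm{VQP}}$ of [16], as well as lower bounds of the form $2^{m^\delta}$, and we derive both from Boolean hypotheses.

Our method follows Jeřábek's proof [21] of open induction in a theory for $\mathrm{TC}^0$. There, Lagrange inversion expresses roots of equations of a special shape by sums and products that can be evaluated by counting, and the theory of valued fields reduces the general case to that shape. We do the same in many variables and at exponential scale. Lagrange inversion gives a formula for symmetric functions of the solutions of a monic system, and a valuation encodes an arbitrary limit by such a system. The outcome is an explicit *linear* functional that performs the passage to the limit. Being linear, it can be applied once, after all the counting has been done, and it merges with the outermost sum.

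The closest recent work is that of Andrews, Garg, and Schost [5], who used explicit implicit-function expansions to compute resultants in the counting hierarchy. Building on it, membership in the closure of the image of a polynomial map was placed in $\mathrm{CH}$ [1, 4], and Bürgisser [12] related the Blum–Shub–Smale and Valiant conjectures. An upper bound in $\mathrm{CH}$ on evaluating border circuits does not by itself give a collapse, since the permanent is in $\mathrm{FP}^{\mathrm{CH}}$ anyway. The linear functional is what makes the difference. It also gives an unconditional upper bound on $\overline{\mathrm{VNP}}$, which we present in Section 7.

## 2 Preliminaries

Arithmetic circuits have binary gates $+,-,\times$, and their inputs are variables and complex constants. We do not restrict their degree. The *border complexity* $\underline L(f)$ is the least $S$ such that $f$ is a coefficientwise limit of polynomials computed by circuits with at most $S$ gates. We put
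$$S(m)=\max\{m,\underline L(\mathrm{per}_m)\}.$$
This function is nondecreasing. It is polynomially bounded if $\mathrm{VNP}\subseteq\overline{\mathrm{VP}}$, and bounded by $2^{(\log m)^{O(1)}}$ if $\mathrm{VNP}\subseteq\overline{\mathrm{VQP}}$.

There are only finitely many circuits of a given size once their constants are replaced by indeterminates. Hence if $\underline L(f)\le S$, there is a single polynomial $\Phi\in\mathbb Z[X,A]$ in variables $X=(X_1,\dots,X_l)$ and $A=(A_1,\dots,A_{2S})$ such that $f$ is a limit of polynomials $\Phi(X,\alpha)$, $\alpha\in\mathbb C^{2S}$. It has a constant-free circuit with at most $S$ gates, and degree at most $2^S$.

The *counting hierarchy* $\mathrm{CH}$ [30] is the union of the classes $\mathrm C_0\mathrm P=\mathrm P$ and $\mathrm C_{j+1}\mathrm P=\mathrm{PP}^{\mathrm C_j\mathrm P}$. By Torán [28], $\mathrm C_j\mathrm P$ also consists of the languages defined by $j$ nested counting quantifiers followed by a polynomial-time predicate. The quasipolynomial counting hierarchy is its closure under quasipolynomial padding, level by level. We will use the completeness of the permanent in the following form [7, 29].

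**Theorem 2.1.** *Every $g\in\#\mathrm P$ can be written as $g(x)=\rho(x,\mathrm{per}\,W(x))$, where $\rho$ and the $0$–$1$ matrix $W(x)$ are computable in polynomial time.* □

We write valuations additively, and we use the following facts from [18, §§2.2, 3.1].

- If $\mathfrak p$ is a prime ideal of a subring $B$ of a field, then some valuation ring of the field contains $B$, and its maximal ideal meets $B$ in $\mathfrak p$.
- A valuation extends to every field extension.
- When adjoining a transcendental element, we may give it a value above, or below, the whole previous value group.

Suppose that $v$ is trivial on a subfield $F$, and that $v(z_1),\dots,v(z_r)$ are *independent*, meaning linearly independent over $\mathbb Z$. Then distinct monomials in the $z_i$ have distinct values. Thus the $z_i$ are algebraically independent over $F$, and the value of a polynomial in $F[z]$ is the least value of its monomials.

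The coefficient of a monomial $M$ in a polynomial $Q$ is denoted $[M]Q$.

## 3 Nested sums

It is convenient to replace languages by functions with values in $\mathbb N$. Let $\#_0=\mathrm{FP}$, and let $\#_{j+1}$ consist of the functions
$$x\mapsto\sum_{y<b(x)}\rho\bigl(x,y,g(x,y)\bigr),\qquad b,\rho\in\mathrm{FP},\quad g\in\#_j.$$
Numbers are written in binary. Thus $\#_1=\#\mathrm P$. Induction on $j$ shows that $\#_j\subseteq\mathrm{FP}^{\mathrm C_j\mathrm P}$. By Torán's characterization, every language in $\mathrm C_j\mathrm P$ is defined by comparing a $\#_j$ function with an $\mathrm{FP}$ function.

**Lemma 3.1.** *In the definition of $\#_{j+1}$, we may let $\rho$ depend on polynomially many values of $\#_j$ functions. For $j\ge1$, the class $\#_j$ is closed under sums $\sum_{y<b(x)}$ with $b\in\mathrm{FP}$, and under products of two functions.*

*Proof:* Closure under polynomial-time substitutions and case distinctions follows by induction on $j$. For $j\ge1$, a further sum can be merged with the outermost one, and a polynomial-time factor can be absorbed into $\rho$. Consequently, polynomially many $\#_j$ values $g_i<2^r$ can be read off the single $\#_j$ value $\sum_i2^{ri}g_i$. This is also true for $j=0$, and it gives the first claim. A product of two $\#_j$ functions is a double sum whose summand depends on two $\#_{j-1}$ values. □

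We will also compute in a finite field $K=\mathbb F_P[\theta]/(q(\theta))$, where the prime $P$ and the irreducible polynomial $q$ are part of the input. A $K$-valued function has *level $j$* if its coordinates in the basis $1,\theta,\theta^2,\dots$ are the residues modulo $P$ of a $\#_j$ function, which takes the index of the coordinate as an additional argument. Lemma 3.1 gives two rules:

- For $j\ge1$, functions of level $j$ are closed under exponential sums and under products of two functions.
- An exponential sum of a polynomial-time function of values of level $j$ has level $j+1$.

If $Q\in K[Z_1,\dots,Z_r]$, and all individual degrees of $Q$ and all exponents $\beta_i$ are less than $|K|-1$, then
$$[Z^\beta]Q=(-1)^r\sum_{\omega\in(K^\times)^r}\omega^{-\beta}Q(\omega).\tag{1}$$
Hence over a sufficiently large field, extraction of a coefficient does not increase a positive level.

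## 4 Lagrange inversion

The following formula is a multivariate relative of Lagrange inversion; see Good [19] and Aizenberg and Yuzhakov [2, §21]. We include an algebraic proof, which is the standard duality argument for complete intersections (cf. [26]).

**Lemma 4.1.** *Let $\Omega$ be an algebraically closed field of characteristic $0$, and $E\ge2$. Let $g_i=A_i^E-h_i$ for $i=1,\dots,s$, where $h_i\in\Omega[A_1,\dots,A_s]$ has degree less than $E$. Assume that the ideal $I=(g_1,\dots,g_s)$ is radical. Let $V\subseteq\Omega^s$ be its zero set, and $J=\det(\partial g_i/\partial A_k)$. Then $|V|=E^s$, and for every $H\in\Omega[A]$ of degree at most $D$,*
$$\operatorname{Tr}(H):=\sum_{\alpha\in V}H(\alpha)=\sum_{k_1,\dots,k_s=0}^{D}\Bigl[\prod_iA_i^{E(k_i+1)-1}\Bigr]\,HJ\prod_ih_i^{k_i}.\tag{2}$$

*Proof:* The monomials with all exponents below $E$ span $\Omega[A]/I$, so $V$ is finite. We work with formal series in the $A_i^{\pm1}$ that have only finitely many terms above each total degree. In this ring,
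$$g_i^{-1}=\sum_{k\ge0}h_i^kA_i^{-E(k+1)},$$
where the $k$th summand has degree at most $-E-k$. Let $\ell(Q)$ be the coefficient of $(A_1\cdots A_s)^{-1}$ in $Q/(g_1\cdots g_s)$. Since $\deg J\le s(E-1)$, only terms with $\sum_ik_i\le D$ contribute to $\ell(HJ)$. Thus the right-hand side of (2) equals $\ell(HJ)$.

If $g_i$ divides $Q$, the series $Q/(g_1\cdots g_s)$ contains no negative powers of $A_i$. Hence $\ell$ vanishes on $I$. Moreover, $\ell(Q)=1$ whenever $Q$ is the sum of $\prod_iA_i^{E-1}$ and terms of smaller total degree.

For $\alpha\in V$, write $g_i=\sum_k(A_k-\alpha_k)g_{ik}$, where $g_{ii}-A_i^{E-1}$ and the $g_{ik}$ with $k\ne i$ have degree less than $E-1$. The determinant $\Delta_\alpha=\det(g_{ik})$ satisfies $\ell(\Delta_\alpha)=1$ and $\Delta_\alpha(\alpha)=J(\alpha)$. By Cramer's rule, $(A_k-\alpha_k)\Delta_\alpha\in I$ for each $k$, so $\Delta_\alpha$ vanishes at all other points of $V$. It follows that $HJ-\sum_\alpha H(\alpha)\Delta_\alpha$ vanishes on $V$, and therefore belongs to $I$. Applying $\ell$ gives (2).

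Finally, the top-degree part of $J$ is $E^s\prod_iA_i^{E-1}$, so $|V|=\ell(J)=E^s$. □

Put $d=E^s$, and let $e_i(H)$ be the $i$th elementary symmetric function of the values $H(\alpha)$, $\alpha\in V$. As in [5, 6], we obtain it from the traces by Newton's identities in exponential form: for $i\le d$,
$$e_i(H)=[Z^i]\sum_{r=0}^d\frac1{r!}\Bigl(\sum_{k=1}^d\frac{(-1)^{k-1}}k\operatorname{Tr}(H^k)Z^k\Bigr)^r.\tag{3}$$
All denominators in this expression divide $(d!)^{d+1}$.

## 5 Limits and valuations

Throughout this section, $F$ is a subfield of $\mathbb C$, and $\Phi\in\mathbb Z[X_1,\dots,X_l,A_1,\dots,A_s]$ has degree less than $E$, where $E\ge2$. We fix $f\in F[X]$ which is a limit of polynomials $\Phi(X,\alpha)$, $\alpha\in\mathbb C^s$. For $\xi\in\mathbb Z^l$, put
$$\varphi_\xi=\Phi(\xi,A)-f(\xi)\in F[A].$$

Let $G$ be a polynomial over $F$ in variables $Y_\xi$, $\xi\in\mathbb Z^l$. Substituting $\Phi(\xi,A)$ for each $Y_\xi$ gives a polynomial $G\langle\Phi\rangle\in F[A]$, and substituting $f(\xi)$ gives a number $G\langle f\rangle\in F$. By continuity, $G\langle\Phi\rangle=0$ implies $G\langle f\rangle=0$. Thus $G\langle\Phi\rangle\mapsto G\langle f\rangle$ is a homomorphism from a subalgebra $B\subseteq F[A]$ onto $F$. We want a formula for it that makes sense, and is linear, on all of $F[A]$.

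**Lemma 5.1.** *There are a valuation $v$ on $F(A)$, trivial on $F$, and polynomials $t_1,\dots,t_s$ such that:*

1. *$v(\varphi_\xi)>0$ for every $\xi\in\mathbb Z^l$.*
2. *The values $v(t_1),\dots,v(t_s)$ are independent.*
3. *Each $t_i$ is one of the variables $A_k$, or $\varphi_\xi$ for some $\xi\in\{0,\dots,E-1\}^l$.*

*Proof:* By interpolation, the $\varphi_\xi$ with $\xi\in\{0,\dots,E-1\}^l$ generate the algebra $B$. They also generate the kernel $\mathfrak m$ of our homomorphism, which is a maximal ideal containing all the $\varphi_\xi$.

We claim the following for every finitely generated domain $B$ over $F$ of dimension $r$, every maximal ideal $\mathfrak m$, and every generating set of $\mathfrak m$. There is a valuation on the fraction field of $B$, nonnegative on $B$ and positive on $\mathfrak m$, under which some $r$ of the generators have independent values.

For $r=0$, take the trivial valuation. For $r>0$, choose a nonzero generator $t_1$, and a prime $\mathfrak p\subseteq\mathfrak m$ minimal over $t_1$. By Krull's principal ideal theorem, $\dim B/\mathfrak p=r-1$. Let $O\supseteq B$ be a valuation ring whose maximal ideal meets $B$ in $\mathfrak p$. The induction hypothesis gives a valuation $w$ on the fraction field of $B/\mathfrak p$, and generators $t_2,\dots,t_r$ whose images have independent values. Extend $w$ to the residue field of $O$, and let $O'\subseteq O$ be the preimage of its valuation ring. Then $O'$ is a valuation ring containing $B$, and its maximal ideal contains $\mathfrak m$. Suppose $\prod_it_i^{n_i}$ is a unit of $O'$. Since $t_2,\dots,t_r$ are units of $O$ and $t_1$ is not, we have $n_1=0$. The other exponents vanish by the choice of $w$. This proves the claim.

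Apply the claim to our $B$. Choose $t_{r+1},\dots,t_s$ among the $A_k$ so that they form a transcendence basis of $F(A)$ over the fraction field of $B$. Adjoin them one by one, each with a value above the previous value group, and then extend the valuation to $F(A)$. □

Adjoin to $F(A)$ a transcendental element $\lambda$ with a value below the whole value group, and extend $v$ to the algebraic closure $\Omega$ of $F(A,\lambda)$. We wish to keep using $A$ as indeterminates, so we denote the corresponding point of $\Omega^s$ by $\alpha^0$. Put
$$\tau_i=t_i(\alpha^0)-\lambda^{-1}(\alpha^0_i)^E.$$
Then $v(\tau_i)=v(t_i(\alpha^0))$, so $\lambda,\tau_1,\dots,\tau_s$ have independent values. We will treat them as indeterminates over $F$ when convenient. The point $\alpha^0$ is a solution of the system
$$A_i^E-\lambda(t_i-\tau_i)=0,\qquad i=1,\dots,s.\tag{4}$$
This is a perturbation in the spirit of Canny [14].

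Lemma 4.1 applies to (4). Indeed, solving for the $\tau_i$ shows that the quotient of $F[\lambda^{\pm1},\tau,A]$ by these equations is the domain $F[\lambda^{\pm1},A]$. Hence the quotient of $F(\lambda,\tau)[A]$ is a finite-dimensional domain, that is, a finite field extension of $F(\lambda,\tau)$. As the characteristic is $0$, it remains reduced over $\Omega$.

From now on, $V$, $\operatorname{Tr}$, and $e_i$ refer to (4), and $d=E^s$. By (2) and (3), $\operatorname{Tr}(H)$ and $e_i(H)$ belong to $F[\lambda,\tau]$ for every $H\in F[A]$.

**Theorem 5.2.** *There are a polynomial $\psi=\varphi_\eta$ with $\eta\in\{0,\dots,E^{s+1}-1\}^l$, an integer $1\le\mu\le d$, and a monomial $M$ in $\lambda,\tau$ with the following properties. The coefficient $\kappa=[M]e_{d-\mu}(\psi)$ is nonzero, and for every $N\ge1$, the linear functional*
$$\Lambda_N(H)=[M^N]\sum_{i=0}^{d-\mu}e_i(\psi^N)\operatorname{Tr}\bigl(H\cdot(-\psi^N)^{d-\mu-i}\bigr)\tag{5}$$
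*satisfies*
$$\Lambda_N\bigl(G\langle\Phi\rangle\bigr)=\mu\kappa^N\,G\langle f\rangle\qquad\text{whenever }\deg G\le N.\tag{6}$$

*Proof:* For $\alpha\in V$, let $\nu(\alpha)$ be the least value of a coefficient of $\Phi(X,\alpha)-f(X)$, or $\infty$ if this polynomial is zero. Then $v(\varphi_\xi(\alpha))\ge\nu(\alpha)$ for all $\xi\in\mathbb Z^l$. Equality holds unless $\xi$ is a zero of a certain nonzero polynomial of degree less than $E$ over the residue field, which has characteristic $0$. The product of these polynomials over all $\alpha\in V$ has degree less than $E^{s+1}$. We can therefore choose $\eta$ in the stated range so that $\psi=\varphi_\eta$ satisfies $v(\psi(\alpha))=\nu(\alpha)$ for every $\alpha\in V$.

Call $\alpha$ *near* if $\nu(\alpha)>0$, and *far* otherwise. Let $\mu$ be the number of near points. It is positive, because $\alpha^0$ is near by Lemma 5.1. Let $\pi\ne0$ be the product of $\psi(\alpha)$ over the far points.

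Let $H=G\langle\Phi\rangle$ with $\deg G\le N$, and consider the polynomial
$$R(U,U')=\prod_{\alpha\in V}\bigl(\psi(\alpha)^N+U+U'H(\alpha)\bigr).$$
If $\alpha$ is near, its factor has coefficients in the valuation ring, and it reduces to $U+U'G\langle f\rangle$ modulo the maximal ideal. If $\alpha$ is far, then $v(\Phi(\xi,\alpha))\ge\nu(\alpha)$ for all $\xi$, whence $v(H(\alpha))\ge N\nu(\alpha)$. Its factor divided by $\psi(\alpha)^N$ thus has coefficients in the valuation ring, and constant term $1$. Writing $\equiv$ for congruence modulo the maximal ideal, we obtain
$$\pi^{-N}R\equiv\bigl(U+U'G\langle f\rangle\bigr)^\mu+\text{terms of total degree greater than }\mu.\tag{7}$$

First take $N=1$ and $G=0$. The coefficient of $U^\mu$ in (7) gives $e_{d-\mu}(\psi)/\pi\equiv1$. Let $\kappa M$ be the term of least value in $e_{d-\mu}(\psi)\in F[\lambda,\tau]$. Then $\pi/(\kappa M)\equiv1$.

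For general $N$ and $G$, let $c=[U^{\mu-1}U']R$. The $k$th elementary symmetric function of the numbers $\psi(\beta)^N$, $\beta\in V\setminus\{\alpha\}$, equals $\sum_{i\le k}e_i(\psi^N)(-\psi(\alpha)^N)^{k-i}$. Multiplying this for $k=d-\mu$ by $H(\alpha)$ and summing over $\alpha$, we see that $c$ is the sum in (5). By (7), $c/(\kappa M)^N\equiv\mu G\langle f\rangle$. In other words,
$$v\bigl(c-\mu\kappa^NG\langle f\rangle M^N\bigr)>v(M^N).$$
Since $\lambda,\tau$ have independent values, the monomial $M^N$ does not occur in this difference. This is (6). □

Notice that $\psi$, $\mu$, $M$, and $\kappa$ do not depend on $N$. This will let us choose a prime not dividing $\kappa$ first, and a degree $N$ depending on the prime afterwards.

## 6 Removing a counting quantifier

We are ready for the main theorem.

**Theorem 6.1.** *Let $j\ge2$ and $g\in\#_{j+1}$. There are $h\in\#_j$, a polynomial $m(n)$, and a constant $c$ such that for every $n$, there are a string $z$ and a prime $P$ of total length at most $S(m(n))^c$ satisfying*
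$$g(x)=h(z,x)\bmod P$$
*for all $x$ of length at most $n$.*

*Proof:* Unfolding the definition, we have $g=g_{j+1}$, where
$$g_{i+1}(x)=\sum_{y<b_i(x)}\rho_i\bigl(x,y,g_i(x,y)\bigr),\qquad i=1,\dots,j,$$
and $g_1\in\#\mathrm P$. By Theorem 2.1, we may modify $\rho_1$ and assume that $g_1(x)=\mathrm{per}\,W(x)$. On inputs of length at most $n$, all values of the $g_i$ that arise are below some $C=2^{n^{O(1)}}$. After padding with identity blocks, all matrices that arise have the same size $m=m(n)\ge n+2$.

Put $S=S(m)$. We call a number *admissible* if it is at most $2^{S^{O(1)}}$, with the implied constant depending only on $g$. Take $\Phi$ for $f=\mathrm{per}_m$ as in Section 2, and apply Section 5 with $F=\mathbb Q$, $s=2S$, and $E=2^S+1$. The points $\xi$ and $\eta$ that define the $t_i$ and $\psi$, and their permanents, have $S^{O(1)}$ bits. Hence the $t_i$ and $\psi$ have integer coefficients and constant-free circuits of size $S^{O(1)}$.

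*Choice of the prime.* Measure an integer polynomial by the sum of the absolute values of its coefficients. This norm is subadditive and submultiplicative, and its logarithm is admissible for the $t_i$, $\psi$, and $J$. The sums and products in (2) and (3) have admissibly many terms. It follows that $(d!)^{d+1}\kappa$ is a nonzero integer of admissible bit length, so it has admissibly many prime divisors. By Chebyshev's bound on the number of primes, there is an admissible prime $P>\max\{d,C\}$ that does not divide it. Then (2), (3), and (5) can be reduced modulo $P$, and $\mu\kappa$ is invertible modulo $P$.

*Arithmetization.* Define integer polynomials in the variables $Y_\xi$ by
$$G_{1,x}=Y_{W(x)},\qquad G_{i+1,x}=\sum_{y<b_i(x)}\ \sum_{a<C}\rho_i(x,y,a)\Bigl(1-\bigl(G_{i,(x,y)}-a\bigr)^{P-1}\Bigr).$$
By Fermat's little theorem and induction on $i$, we have $G_{i,x}\langle f\rangle\equiv g_i(x)\pmod P$. The degree of $G_{j+1,x}$ is at most the admissible number $N=(P-1)^j$. Put $H_x=G_{j+1,x}\langle\Phi\rangle\in\mathbb Z[A]$. Theorem 5.2 gives
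$$g(x)\equiv(\mu\kappa^N)^{-1}\Lambda_N(H_x)\pmod P.\tag{8}$$
Since $g(x)<P$, it remains to compute the right-hand side at level $j$.

*Evaluation.* All polynomials from which we extract coefficients in (2), (3), and (5) have admissible degrees, and the extracted monomials have admissible exponents. Choose an extension $K$ of $\mathbb F_P$ of admissible size, large enough for (1) to apply in every case. Let $z$ list the following data, padded to length at least $S$:

- the circuits for $\Phi$, the $t_i$, and $\psi$;
- the numbers $m,C,E,\mu,N$, the exponents of $M$, and a degree bound $D$ valid for all uses of (2);
- the field $K$, a generator $\gamma$ of $\mathbb F_P^\times$, and the residue of $(\mu\kappa^N)^{-1}$.

The length of $z$ is $S^{O(1)}$. All functions below take $z$ as an argument. We evaluate polynomials in $A$ at points $\omega\in K^s$, and polynomials in $\lambda,\tau$ at points of $K^{s+1}$.

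(a) The value of $G_{1,x}\langle\Phi\rangle$ at $\omega$ is $\Phi(W(x),\omega)$, which has level $0$. This is where a level is saved. Powers in $K$ are computable in polynomial time, so the value of $G_{i+1,x}\langle\Phi\rangle$ has level $i$ by induction. In particular, $H_x(\omega)$ has level $j$.

(b) Given values of $A$, $\lambda$, and $\tau$, we can compute $J$ and the powers of $h_i=\lambda(t_i-\tau_i)$ in polynomial time. By (1) and (2), the value of $\operatorname{Tr}(H)$ is an exponential sum of values $H(\omega)$ with polynomial-time weights. Thus $\operatorname{Tr}(\psi^{Nk})$ has level $1$, and $\operatorname{Tr}(H_x\cdot(-\psi^N)^k)$ has level $j$, as functions of $k\le d$ and the other arguments.

(c) The inner sum in (3) for $H=\psi^N$, evaluated at $Z\in K$, has level $1$. For $r\le d$, we have $r!\equiv\gamma^{L(r)}\pmod P$, where $L(r)$ is the sum of all $e<P-1$ such that $1\le(\gamma^e\bmod P)\le r$. This function $L$ is in $\#_1$. Hence each summand of the outer sum in (3) is a polynomial-time function of values of level $1$. Summing over $r$ and using (1), we see that $e_i(\psi^N)$ has level $2$.

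(d) As $j\ge2$, the products in (5) have level $j$. So does their sum over $i$, and by (1), so does its coefficient at $M^N$.

Thus the right-hand side of (8) has level $j$. Its coordinate at the basis element $1$ supplies $h$. The algorithms described depend only on $g$, so the same $h$ works for all $n$. □

**Corollary 6.2.** *Let $j\ge2$. Every language in $\mathrm C_{j+1}\mathrm P$ has Boolean circuits of size $S(n^{O(1)})^{O(1)}$ with oracle gates for a language in $\mathrm C_j\mathrm P$. Consequently:*

1. *If some language in $\mathrm C_3\mathrm P$ has no $\mathrm C_2\mathrm P$-oracle circuits of quasipolynomial size, then $\mathrm{VNP}\not\subseteq\overline{\mathrm{VQP}}$ over $\mathbb C$.*
2. *If some language in $\mathrm C_3\mathrm P$ requires $\mathrm C_2\mathrm P$-oracle circuits of size $2^{n^\varepsilon}$ for some $\varepsilon>0$ and all large $n$, then $\underline L(\mathrm{per}_m)\ge2^{m^\delta}$ for some $\delta>0$ and all large $m$.*

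*Proof:* Combine Theorem 6.1 with the relation between $\#_j$ and $\mathrm C_j\mathrm P$ from Section 3. For the last item, use that $S$ is nondecreasing. □

The determinant has circuits of polynomial size, so the same conclusions hold for the border determinantal complexity of the permanent. An argument in the style of Karp and Lipton [22] turns the corollary into a uniform collapse.

**Corollary 6.3.** *If $\mathrm{VNP}\subseteq\overline{\mathrm{VQP}}$ over $\mathbb C$, the quasipolynomial counting hierarchy collapses to its fourth level. If $\mathrm{VNP}\subseteq\overline{\mathrm{VP}}$, then $\mathrm{CH}=\mathrm P^{\mathrm C_3\mathrm P}$.*

*Proof:* Assume that $S$ is quasipolynomially bounded, and let $\mathcal O$ be a complete language for $\mathrm C_2\mathrm P$. We show by induction on $i$ that every $g\in\#_i$ can be written on inputs of length at most $n$ as $h(z,x)\bmod P$, where $h\in\#_2$, and where $z$ and the modulus $P$ are computable from $1^n$ in quasipolynomial time with a $\Sigma_2^{\mathcal O}$ oracle. For $i\le2$, take $h=g$ and a large power of $2$.

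For the induction step, let $g(x)=\sum_{y<b(x)}\rho(x,y,g_0(x,y))$, and compute such a representation of $g_0$. After substituting it, the partial sum $g^*(x,t)$ over $y<\min\{t,b(x)\}$ becomes a $\#_3$ function of $x$, $t$, and the advice for $g_0$. By Theorem 6.1, it has a representation by a $\#_2$ function with advice of quasipolynomial length. A candidate advice is correct for all $t\le b(x)$ if and only if the function it defines satisfies
$$g^*(x,0)=0,\qquad g^*(x,t+1)=g^*(x,t)+\rho\bigl(x,t,g_0(x,t)\bigr)$$
for all $x$ of length at most $n$ and all $t<b(x)$. This is a $\mathrm{coNP}^{\mathcal O}$ condition on the advice. We can therefore find a correct advice by binary search with a $\Sigma_2^{\mathcal O}$ oracle, and then use $g(x)=g^*(x,b(x))$.

Toda's theorem [27] relativizes, giving $\Sigma_2^{\mathcal O}\subseteq\mathrm P^{\mathrm C_3\mathrm P}$. Thus every language in $\mathrm{CH}$ is decidable in quasipolynomial time with a $\mathrm C_3\mathrm P$ oracle. By padding, the same holds for the quasipolynomial hierarchy. If $S$ is polynomially bounded, then so are all the running times above. □

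## 7 Application to the closure of VNP

So far we used Theorem 5.2 only for a polynomial with integer coefficients. Over $\mathbb C$, it gives an upper bound on arbitrary limits.

By Valiant's completeness theorem [29], we may define $\overline{\mathrm{VNP}}$ as the class of families $(f_n)$ in polynomially many variables such that $f_n$ is a limit of projections of $\mathrm{per}_m$ for some $m=n^{O(1)}$. This class includes $\overline{\mathrm{VP}}$.

Call a family of integer polynomials *explicit* if it has $n^{O(1)}$ variables, its degrees and the bit lengths of its coefficients are at most $2^{n^{O(1)}}$, and the sign and any given bit of any given coefficient are computable in $\mathrm{CH}/\mathrm{poly}$. Exponents and bit positions are given in binary, and the family may have further indices of polynomial length. This is essentially the nonuniform version of the class $\mathrm{VCH}^0$ studied in [12, 23].

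Explicit families of integers are closed under sums and products of exponentially many terms, and under integer division [11, Thm. 3.10]; see also [3]. Closure under such sums and products extends to polynomials. Indeed, substituting rapidly increasing powers of $2$ for the variables turns a polynomial into an integer, and after adding an offset to take care of signs, its coefficients can be read off as blocks of bits. Explicit polynomials are clearly closed under extraction of coefficients and partial derivatives as well.

**Theorem 7.1.** *For every $(f_n)\in\overline{\mathrm{VNP}}$, there are an explicit family $Q_n(X,Z)$, of polynomially bounded degree in $X$, and tuples $c_n$ of complex numbers such that $f_n(X)=Q_n(X,c_n)$.*

*Proof:* There are finitely many ways to fill a matrix with variables $X_i$ and distinct parameters $A_k$. Hence $f=f_n$ is a limit of polynomials $\Phi(X,\alpha)$, where $\Phi$ is the permanent of one such $m\times m$ matrix. Apply Theorem 5.2 with $F=\mathbb C$, $s=m^2$, $E=m+1$, and $N=1$. By interpolation, each coefficient of $\Phi$ with respect to $X$ is a linear combination of the $\Phi(\xi,A)$, and the same combination of the $f(\xi)$ gives the corresponding coefficient of $f$. Applying $\Lambda_1$ coefficientwise, we obtain
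$$\Lambda_1\bigl(\Phi(X,A)\bigr)=\mu\kappa f(X).$$

Complex numbers enter (2), (3), and (5) only through the at most $s+1$ values $f(\xi)$ that occur in the $t_i$ and $\psi$. Replace these by new variables, and multiply the resulting expression by $(d!)^{d+1}$. We get an integer polynomial of degree at most $m$ in $X$. It is built from variables and integers by a constant number of rounds of the operations listed above, with the permanent and $J$ expanded as sums over permutations. The pattern of the matrix, the points $\xi$ and $\eta$, the number $\mu$, and the exponents of $M$ form advice of polynomial length. The polynomial is therefore explicit. It remains to multiply it by one more variable, to which we assign the value $((d!)^{d+1}\mu\kappa)^{-1}$. □

**Corollary 7.2.** *If $\mathrm{PP}\subseteq\mathrm P/\mathrm{poly}$, then $\overline{\mathrm{VNP}}=\mathrm{VNP}$ over $\mathbb C$.*

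*Proof:* The assumption gives $\mathrm{CH}/\mathrm{poly}=\mathrm P/\mathrm{poly}$. Write $Q_n$ as a signed sum of terms $2^iX^\beta Z^{\beta'}$ with coefficients $0$ or $1$. Following Koiran and Perifel [23], introduce new variables for $2^{2^k}$, $X_r^{2^k}$, and $Z_r^{2^k}$. This gives a multilinear polynomial in polynomially many variables, whose coefficients $0,\pm1$ are computable in $\mathrm P/\mathrm{poly}$. It is in $\mathrm{VNP}$ by Valiant's criterion [29]. We recover $f_n$ by substituting constants and powers of the $X_r$ of polynomial degree, which preserves membership in $\mathrm{VNP}$. □

Thus a proof that $\overline{\mathrm{VP}}\not\subseteq\mathrm{VNP}$ would also prove a superpolynomial lower bound on general Boolean circuits.

## 8 Conclusion

Over the complex numbers, the border complexity of the permanent is bounded below, up to polynomial changes of parameters, by the cost of simulating $\mathrm C_3\mathrm P$ with a $\mathrm C_2\mathrm P$ oracle. Limits do not let small circuits for the permanent escape Boolean consequences.

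The consequences are weaker than those known for exact circuits. We need two levels of counting to evaluate the elementary symmetric functions in (5), and we do not see how to avoid them.

**Question 8.1.** *Does $\mathrm{VNP}\subseteq\overline{\mathrm{VQP}}$ imply that $\mathrm C_2\mathrm P$ has quasipolynomial circuits with a $\mathrm{PP}$ oracle? Does it imply a collapse of the quasipolynomial analogue of the polynomial hierarchy?*

The same symmetric functions are the reason why Theorem 7.1 stops short of $\overline{\mathrm{VP}}\subseteq\mathrm{VNP}$, which remains open. Our proof of Theorem 6.1 also relies on characteristic $0$, as it needs a prime larger than the numbers being counted.

**Problem 8.2.** *Derive a Boolean collapse from $\mathrm{VNP}\subseteq\overline{\mathrm{VQP}}$ over $\overline{\mathbb F}_p$ for a fixed prime $p$.*
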